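\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\hL}{\widehat L}
\newcommand{\hK}{\widehat K}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{Uniruled rational covers of Fano hypersurfaces of index one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V\subset\PP^{M+1}$ be a very general complex hypersurface of degree $M+1$, with $M$ large. We prove that a dominant, generically finite rational map from a uniruled variety to $V$ is either birational or has degree greater than $\exp(M^{1/6}/7)$. More precisely, the degree is congruent to $0$ or $1$ modulo every prime between $10^4$ and $M^{1/6}/3$. The map is not assumed to be Galois. This establishes Pukhlikov's conjecture on absolute rigidity for $V$ in all degrees outside a very sparse set.
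\end{abstract}

\maketitle
\tableofcontents

\section{Statement of the main results}

The unirationality problem asks whether every rationally connected variety is dominated by a projective space. Pukhlikov \cite{P20} proposed that many Fano varieties are not even dominated by any other rationally connected variety of the same dimension. Call a dominant, generically finite rational map a \emph{rational cover}. His \emph{conjecture on absolute rigidity} predicts that a rational cover of a divisorially canonical Fano variety by a rationally connected variety is birational. The basic example of a divisorially canonical variety is a general hypersurface of degree $M+1$ in $\PP^{M+1}$, for $M\geqslant5$ \cite{P05}.

Pukhlikov proved the prediction for Galois covers whose group is abelian \cite{P20} or, more generally, not perfect \cite{P21}. This settles degree $2$. It does not settle degree $3$, since the Galois closure of a rationally connected cover need not be rationally connected.

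In this paper we treat arbitrary covers. A complex hypersurface is called \emph{very general} if it has an equation whose coefficients are algebraically independent over $\mathbb Q$.

\begin{theorem}\label{main}
There is an integer $M_0$ with the following property. Let $M\geqslant M_0$, let $V\subset\PP^{M+1}$ be a very general hypersurface of degree $M+1$, and let $X\dashrightarrow V$ be a rational cover of degree $d$, where $X$ is uniruled. Then
\[
d\equiv0\quad\text{or}\quad d\equiv1\pmod p
\]
for every prime $p$ with $10^4<p\leqslant\frac13M^{1/6}$. If $X$ is birational to a Mori fibre space over a base of positive dimension, then all these primes divide $d$.
\end{theorem}

The product of these primes divides $d(d-1)$. By the prime number theorem it equals $\exp((\frac13+o(1))M^{1/6})$. Increasing $M_0$, we obtain a gap in the possible degrees.

\begin{corollary}\label{gap}
In the situation of Theorem~\ref{main}, either $X\dashrightarrow V$ is birational or
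\[
d>\exp\left(M^{1/6}/7\right).
\]
\end{corollary}

Rationally connected varieties are uniruled, so absolute rigidity holds in every bounded range of degrees once the dimension is large.

\begin{corollary}
Fix $d_0$. For all sufficiently large $M$, a very general hypersurface of degree $M+1$ in $\PP^{M+1}$ has no rationally connected rational cover of any of the degrees $2,3,\dots,d_0$.
\end{corollary}

As $V$ is uniruled, it does have ruled covers of large degree. A lower bound is therefore the most one can expect for uniruled $X$. We do not prove that $V$ is not unirational. The constant $M_0$ is very large, and we have not tried to optimize it.

The proof uses a degeneration of $V$ to a variety $V_0$ in characteristic $p$. We show that every non-trivial separable cover of $V_0$ carries a pluricanonical form. We also show that such a cover cannot be a component of a degeneration of a uniruled variety, and that at most one component of the degeneration of $X$ maps birationally onto $V_0$. All other components dominating $V_0$ are inseparable over it, which gives the congruence. Resolution of singularities and the minimal model program are used only in characteristic zero.

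\section{A degeneration of the hypersurface}\label{sec:deg}

From now on $n=M+1$ is large, $p$ is a prime as in Theorem~\ref{main}, and $k$ is an algebraically closed field of characteristic $p$ with the cardinality of the continuum. Choose integers $\delta$ and $b$, both congruent to $n$ modulo $p$, such that
\[
3p^2\leqslant\delta<3p^2+p,\qquad \sqrt n/3\leqslant b\leqslant\sqrt n/2,
\]
and write $n=pa+\delta$. For large $n$ we have $a\geqslant n^{5/6}$ and
\begin{equation}\label{num}
(p+1)\delta+3p^2<b,\qquad pb\leqslant a,\qquad 2b^2\leqslant n<\binom{2b}{b}.
\end{equation}
Put $S=k[x_0,\dots,x_n]$ and $\overline S=S/(x_0^p,\dots,x_n^p)$. Choose general forms $h$ of degree $a$, $f$ of degree $\delta$, and $G_0,\dots,G_n$ of degree $b$.

\begin{lemma}\label{forms}
These forms have the following properties.
\begin{itemize}
\item[(F1)] Let $F$ be $h$, or $f$, or a non-trivial linear combination of the $G_i$ over any extension of $k$. Then multiplication by $F^{p-1}$ is injective on $\overline S_j$ for $j<\deg F$.
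\item[(F2)] If $j\leqslant(p+1)a$, every element of $\overline S_j$ killed by $h$ is a multiple of $h^{p-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
The conditions are open; for the $G_i$ this uses the completeness of $\PP^n$. So it suffices to give examples.

A form $F$ of degree $c$ makes $\overline S$ a graded module over $k[t]/(t^p)$. Such a module is a sum of Jordan blocks. A block of length $\lambda$ generated in degree $i$ has \emph{centre} $i+(\lambda-1)c/2$. The blocks of length $p$ are free, and on them $\ker t=\operatorname{im}t^{p-1}$ and $\ker t^{p-1}=\operatorname{im}t$. Hence (F1) holds for $F$ if all non-free blocks are generated in degrees $\geqslant c$. Similarly, (F2) holds if the non-free blocks for $h$ are generated in degrees $>(p+1)a$.

Our examples are sums of forms in disjoint groups of variables. Then $\overline S$ is the tensor product of the corresponding modules, with $t$ acting by the Leibniz rule. Unused variables give a further factor with $t=0$, which only raises degrees. A tensor product with a free factor is free.

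Suppose that $F$ is a sum of $c$ non-zero multilinear forms of degree $c$ in disjoint groups. In each factor the element $1$ generates a free block, which splits off. The other blocks of that factor are generated in positive degrees. So the non-free blocks of $\overline S$ are generated in degrees $\geqslant c$. This gives $f$. For the $G_i$, take $b$ groups of $2b$ variables. In each group choose $n+1$ distinct squarefree monomials of degree $b$, and let $G_i$ be the sum of the $i$-th monomials of all the groups.

To construct $h$, put $\nu=\lfloor a/2^{11}\rfloor$. We claim that a general form of degree $a$ in $\nu$ variables acts injectively, modulo $p$-th powers, in each degree $j\leqslant2\nu$. Let $A\ne0$ have degree $j$. At least $\nu/2$ variables have exponent $\leqslant4$ in the leading monomial of $A$. Form $\lfloor\nu/4\rfloor$ disjoint pairs of them, and distribute the degree $a$ among the pairs so that each receives $2^{13}$ or $2^{13}+1$. As $p>10^4$, we find at least $2^{13\lfloor\nu/4\rfloor}\geqslant8^\nu$ monomials of degree $a$ whose product with that leading monomial is non-zero. So the forms killing $A$ have codimension at least $8^\nu$. Since $A$ varies in a space of dimension less than $8^\nu$, the claim follows.

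Every block for such a form has centre $\geqslant2\nu$. For blocks of length one this is the claim, and longer blocks have centre $\geqslant a/2$. Let $h$ be the sum of $2^{11}p$ such forms in disjoint groups.

The centre of a non-free block in a tensor product of blocks is the sum of the centres of the factors. Indeed, let $J_\lambda$ be the block of length $\lambda$ and centre $0$. Then $J_2\otimes J_\lambda=J_{\lambda+1}\oplus J_{\lambda-1}$ for $\lambda<p$. Thus every $J_\lambda$ is a summand of a tensor power of $J_2$, and all non-free summands of these powers have centre $0$.

The non-free blocks for $h$ therefore have centre at least $2^{12}p\nu>\frac32pa$. They are generated in degrees greater than $\frac32pa-\frac12(p-2)a=(p+1)a$.
\end{proof}

Let $W=\{h=0\}\subset\PP^n$, a smooth hypersurface. Give $y$ the degree $a$ and set
\[
g=\sum_{i=0}^nx_i^{\,n-b}G_i,\qquad R=S[y]/(h,\;g-y^pf),\qquad V_0=\operatorname{Proj}R.
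\]
Let $V_0^\circ\subset V_0$ be the open set where some $x_i$ is non-zero.

\begin{lemma}\label{ufd}
The singularities of $V_0^\circ$ are isolated, and $R$ is a unique factorization domain.
\end{lemma}

\begin{proof}
In the chart $x_i=1$, a point $(x,c)\in W\times\mathbb A^1$ is a singular point of $V_0$ exactly when the $1$-jet of $(g-c^pf)|_W$ at $x$ vanishes. This imposes $M+1$ independent conditions on $G_i$, and $\dim(W\times\mathbb A^1)=M+1$. The first claim follows. Thus $R$ is a graded complete intersection whose singular locus has dimension at most one. A complete intersection that is regular in codimension $3$ is factorial \cite[XI, 3.14]{SGA2}.
\end{proof}

\begin{lemma}\label{lift}
Let $K$ be the field of fractions of the Witt vectors of $k$. Under a suitable isomorphism $\overline K\cong\mathbb C$, the hypersurface $V$ is defined over $K$, and the valuation of $K$ extends to a valuation $w_0$ of $K(V)$ with the same value group and with residue field $k(V_0)$.
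\end{lemma}

\begin{proof}
Lift $h,f,g$ to forms $\tilde h,\tilde f,\tilde g$. The equations $\tilde h=py$ and $\tilde g=y^p\tilde f$ define a flat family with integral special fibre $V_0$. Its generic fibre is the hypersurface $p^p\tilde g-\tilde h^p\tilde f=0$. Every residue class modulo $p$ is uncountable, so we can choose $\tilde g$ to make the coefficients of this equation algebraically independent over $\mathbb Q$. Some isomorphism $\overline K\cong\mathbb C$ takes them to the coefficients of $V$. Let $w_0$ be the order of vanishing along $V_0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $L$ be a function field of dimension $M$ over $k$. A \emph{model} is a normal projective variety with function field $L$. By a \emph{b-divisor} we mean a Cartier divisor on a model, identified with its pull-backs to higher models. Effectivity, bigness and intersection numbers make sense for b-divisors. So does the maximum of finitely many of them, which corresponds to the sum of their invertible subsheaves of $L$.

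For a finite-dimensional subspace $0\ne U\subset L$, let $B(U)$ be the smallest b-divisor with $\dv(u)+B(U)\geqslant0$ for all non-zero $u\in U$. It is base point free. For a model $Y$, the image of $\Omega^M_Y$ in $\omega_L=\Omega^M_{L/k}$ generates an invertible sheaf on some higher model. Its class is the \emph{Mather canonical class} $\hK_Y$.

\begin{definition}
A \emph{graded series} in $L$ is a sequence of finite-dimensional subspaces $U_l\subset L$ such that $U_jU_l\subset U_{j+l}$, $\dim U_l=O(l^M)$, and, for all $l$ from some $l_0\geqslant1$ on, the ratios of elements of $U_l$ generate $L$.
\end{definition}

Given a graded series, write $B_l=B(U_l)$ and put
\[
v=\lim_{l\to\infty}\frac{B_l^M}{l^M},\qquad
\gamma(D)=\lim_{l\to\infty}\frac{D\cdot B_l^{M-1}}{l^{M-1}},\qquad
e_l=lv-\gamma(B_l),\qquad
\kappa=\sup_Y\gamma(\hK_Y).
\]
Define the numbers $\beta_l$ by
\[
\dim U_l=v\,\frac{l^M}{M!}+\beta_l\,\frac{l^{M-1}}{(M-1)!}.
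\]
The first of our two main tools replaces the Riemann--Roch theorem for series that need not be finitely generated.

\begin{proposition}\label{hilb}
\emph{(i)} The limits exist, $0<v<\infty$, $\dim U_l\sim vl^M/M!$, and $0\leqslant e_l=o(l)$. The function $\gamma$ is additive, zero on principal divisors and non-negative on effective b-divisors. For nef $D$ one has $\gamma(D)^M\geqslant D^Mv^{M-1}$.

\emph{(ii)} For every model $Y$,
\[
\beta_l+(1+o(1))\,e_l\leqslant-\tfrac12\gamma(\hK_Y)+o(1).
\]
\end{proposition}

The proof occupies Section~\ref{sec:hilb}. The second tool is specific to $V_0$.

\begin{proposition}\label{adj}
Consider a graded series in a finite separable extension $L$ of $k(V_0)$.

\emph{(i)} If $L\ne k(V_0)$, then $\kappa\geqslant0$.

\emph{(ii)} If $L=k(V_0)$, then $\kappa+\gamma(N)\geqslant0$ for every big b-divisor $N$.
\end{proposition}

This is proved in Section~\ref{sec:adj}. We now deduce the theorem.

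Since $X$ is uniruled, we may replace it by a Mori fibre space $X\to Z$ \cite{BCHM}. After a finite extension of $K$, everything is defined over $K$. Let $w_1,w_2,\dots$ be the extensions of $w_0$ to $K(X)$. Their residue fields are finitely generated over the algebraically closed field $k$. By Epp's theorem on elimination of ramification \cite{Epp}, after a further finite extension they all have the same value group as $K$. Later extensions of $K$ preserve this property and the residue fields. We normalize the value group to be $\mathbb Z$.

Let $L_i$ be the residue field of $w_i$. Then $d=\sum_i[L_i:k(V_0)]$. Call $w_i$ \emph{separable} if $L_i/k(V_0)$ is separable. The other terms of the sum are divisible by $p$, so the theorem follows from the next three steps.

\medskip
{\bf Step 1.} \emph{If $w_i$ is separable, then $L_i=k(V_0)$.}

Choose an ample Cartier divisor $P$ with $K_X\cdot P^{M-1}<0$. Any ample divisor will do after adding the pull-back of a sufficiently ample divisor on $Z$. The elements $s\in H^0(X,lP)\subset K(X)$ with $w_i(s)\geqslant0$ form a lattice, because $K$ is complete. Let $U_l\subset L_i$ be the space of their residues. Then $\dim U_l=h^0(X,lP)$. Every rational function on $X$ is a ratio of two sections of $lP$ for all large $l$, so the $U_l$ form a graded series.

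By Riemann--Roch, $\beta_l\to-\frac12K_X\cdot P^{M-1}>0$. Proposition~\ref{hilb} gives $\kappa<0$, and Proposition~\ref{adj}(i) gives $L_i=k(V_0)$.

\medskip
{\bf Step 2.} \emph{If $\dim Z>0$, then no $w_i$ is separable.}

Suppose that $w_i$ is separable. The transcendence degree of $L_i$ over the residue field of $w_i|_{K(Z)}$ is at most $M-\dim Z$. So some $\psi\in K(Z)$ has a non-constant residue in $L_i$. This residue is not an $\ell$-th power for a large prime $\ell\ne p$.

The field $K(X)(\psi^{1/\ell})$ defines a geometrically irreducible cover of $V$. It is uniruled, since it is obtained from $X\to Z$ by base change. The valuation $w_i$ extends to it with the same value group and with a separable residue extension of degree $\ell$. This contradicts Step 1 for the new cover.

\medskip
{\bf Step 3.} \emph{If $Z$ is a point, then at most one $w_i$ is separable.}

Suppose that $w_1$ and $w_2$ are separable, so that $L_1=L_2=k(V_0)$. Now $X$ is Fano. Put $\Gamma_l=H^0(X,-lK_X)\subset K(X)$ and $v=(-K_X)^M$. Riemann--Roch, applied on each residue class modulo the Cartier index of $K_X$, gives
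\[
\dim\Gamma_l=v\,\frac{l^M}{M!}+\frac v2\,\frac{l^{M-1}}{(M-1)!}+O(l^{M-2})
\]
for all $l$. For real $t$ define
\begin{align*}
U_{1,l}(t)&=\text{the $w_1$-residues of }\{s\in\Gamma_l: w_1(s)\geqslant0,\ w_2(s)\geqslant tl\},\\
U_{2,l}(t)&=\text{the $w_2$-residues of }\{s\in\Gamma_l: w_2(s)\geqslant0,\ w_1(s)\geqslant-tl\}.
\end{align*}
Put $\lambda=w_2-w_1$, and choose a basis of $\Gamma_l$ adapted to both lattices. The two spaces have as dimensions the numbers of basis vectors with $\lambda\geqslant tl$ and with $\lambda\leqslant tl$. For irrational $t$ these add up to $\dim\Gamma_l$.

As $w_1\ne w_2$, some $\Gamma_m$ contains $s,s'$ with $\lambda(s')<\lambda(s)$. Fix an irrational $t$ between $\lambda(s')/m$ and $\lambda(s)/m$. Multiplication by high powers of $s$ shows that $U_{1,\bullet}(\tau)$ is a graded series for every $\tau<\lambda(s)/m$. Using $s'$, we see that $U_{2,\bullet}(t)$ is one too. We mark the invariants of $U_{1,\bullet}(t)$ and $U_{2,\bullet}(t)$ by the subscripts $1$ and $2$, and let $j$ be a common value of $l_0$.

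We have $v_1+v_2=v$ and $\beta_{1,l}+\beta_{2,l}\to v/2$. By Proposition~\ref{hilb}, the $e_{i,l}$ are bounded, the $\kappa_i$ are finite, and
\begin{equation}\label{upper}
\kappa_1+\kappa_2+v+2\limsup_l\,(e_{1,l}+e_{2,l})\leqslant0.
\end{equation}
Put $\bar e_{i,r}=\frac1r\sum_{l=j}^re_{i,l}$. We will find $c>0$ such that, along an infinite sequence of integers $r$,
\begin{equation}\label{lower}
\kappa_1+v_1+2\bar e_{1,r}\geqslant c+o(1),\qquad
\kappa_2+v_2+2\bar e_{2,r}\geqslant o(1).
\end{equation}
The sum of these inequalities contradicts \eqref{upper}.

Write $B_l(\tau)=B(U_{1,l}(\tau))$, $B_l=B_l(t)$ and $\varphi(\tau)=\sup_l\gamma_1(B_l(\tau))/l$. All the $U_{1,\bullet}(\tau)$ lie in the series of all $w_1$-residues, which has volume $v$. Hence $\varphi\leqslant v$. The function $\varphi$ is non-increasing, and it is concave because $w_1$ and $w_2$ are additive on products. Also $\varphi(t)=v_1$.

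For fixed $l$ and $\tau\ll0$ the condition on $w_2$ is vacuous. Since $v>v_1$, the last inequality in Proposition~\ref{hilb}(i) gives $\varphi(\tau)>v_1$ for $\tau\ll0$. By concavity there is $\sigma>0$ with
\begin{equation}\label{slope}
\varphi(t+\varepsilon)\leqslant v_1-\sigma\varepsilon\qquad\text{for all small }\varepsilon>0.
\end{equation}

Since $t$ is irrational, there are infinitely many $r$ such that $\lceil tl\rceil-tl\geqslant\frac1{2j}$ for $r<l\leqslant r+j$. Take a large such $r$ and put $t'=t+\frac1{2j(r+j)}$. As $w_2$ is integer valued, $B_l=B_l(t')$ for these $l$. Consider the b-divisor
\[
N=\max_{r\leqslant l<r+j}(B_{l+1}-B_l).
\]
It is big, since $jN\geqslant B_{r+j}-B_r\geqslant B_j$.

To bound $N$ from above, let $Q$ be a multiple of $(r+j)!$. Put $P=B_Q/Q$, $P'=B_Q(t')/Q$ and $E_l=lP-B_l$ for $j\leqslant l\leqslant r+j$. Then $P'\leqslant P$, $E_l\geqslant0$ and $E_l\leqslant E_i+E_{l-i}$. Averaging the last inequality over $j\leqslant i\leqslant l-j$ gives, for $l\geqslant r$,
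\[
E_l\leqslant E:=\frac2{r-2j}\sum_{i=j}^{r+j}E_i.
\]
For $r\leqslant l<r+j$ it follows that
\[
B_{l+1}-B_l\leqslant(l+1)P'-lP+E\leqslant P-r(P-P')+E.
\]
So the right hand side dominates $N$. Apply $\gamma_1$, let $Q\to\infty$ and use \eqref{slope}. We obtain
\[
\gamma_1(N)\leqslant v_1-\frac\sigma{2j}+2\bar e_{1,r}+o(1).
\]
By Proposition~\ref{adj}(ii), the first inequality of \eqref{lower} holds with $c=\sigma/(2j)$. The same argument for the second series, with $P'=P$, gives the second inequality for all large $r$. This proves Theorem~\ref{main}, granting the two propositions. \qed

\section{The second term of the Hilbert function}\label{sec:hilb}

Here we prove Proposition~\ref{hilb}. Intersection numbers of nef b-divisors are monotone in each argument, and $B_j+B_l\leqslant B_{j+l}$. Hence, for nef $D_1,\dots,D_i$, the sequence $D_1\cdots D_iB_l^{M-i}/l^{M-i}$ tends to its supremum. As $U_j$ defines a birational map for $j\geqslant l_0$, its $i$-th power has dimension asymptotic to $B_j^Mi^M/M!$. Therefore
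\[
0<v\leqslant\liminf_l M!\dim U_l/l^M<\infty.
\]
Every finite-dimensional subspace of $L$ lies in some $s^{-1}U_j$. So every b-divisor is at most $B_j+\dv(s)$ for some $j$ and $s$, and all the suprema are finite. By additivity, $\gamma$ is defined on all b-divisors.

We have $B_l^M/l^{M-1}\leqslant\gamma(B_l)\leqslant lv$, which gives $0\leqslant e_l=o(l)$. The last assertion of (i) is the limit of the Khovanskii--Teissier inequality
\[
(D\cdot B_l^{M-1})^M\geqslant D^M(B_l^M)^{M-1},
\]
see \cite[\S1.6]{Laz}. The upper bound on $\dim U_l$ required in (i) follows from (ii), to which we turn.

\medskip
{\bf Step 1. A uniform bound.} Let $D$ be a nef Cartier divisor on an integral projective variety of dimension $m$. Let $H$ be a base point free divisor defining a birational map. Then
\begin{equation}\label{crude}
h^0(D)\leqslant(D+mH)^m/m!.
\end{equation}
Indeed, choose sections $t_0,\dots,t_m$ of $H$ such that the $t_i/t_0$ form a $p$-basis of the function field. Let $q$ be a power of $p$, and let $s$ run over a basis of $H^0(D)$. The sections
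\[
s^qt_0^{mq-|I|}t_1^{I_1}\cdots t_m^{I_m},\qquad 0\leqslant I_i<q,
\]
of $q(D+mH)$ are linearly independent. Letting $q\to\infty$ gives \eqref{crude}.

\medskip
{\bf Step 2. The Frobenius bundle.} Fix a model $Y$ and a power $q$ of $p$, and put $r=q^M$. On a suitable higher model $Y'$, the sheaf $\cE=\cO_{Y'}\cdot\cO_Y^{1/q}\subset L^{1/q}$ is locally free of rank $r$. We claim that
\begin{equation}\label{det}
\gamma(\det\cE)\geqslant r\,\frac{q-1}{2q}\,\gamma(\hK_Y).
\end{equation}

Let $u$ and $z$ be two $p$-bases of $L$. Let $\Delta$ be the determinant of the transition matrix between the bases $u^{I/q}$ and $z^{I/q}$ of $L^{1/q}$, where $0\leqslant I_i<q$. We can compute $\Delta^q$ in $L\otimes_{L^q}L=L[\epsilon_1,\dots,\epsilon_M]/(\epsilon_i^q)$, where $\epsilon_i=1\otimes z_i-z_i\otimes1$. Passing from the monomials in $1\otimes z_i$ to those in $\epsilon_i$ is unitriangular, and likewise for $u$.

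On the associated graded ring the change of variables acts through the Jacobian matrix. Its determinant there is a character of $GL_M$, which we identify by evaluating on scalars. The result is
\[
\Delta=\det(\partial u/\partial z)^{\,r(q-1)/(2q)}.
\]
On a high enough model the Mather sheaf is locally generated by forms $du_1\wedge\dots\wedge du_M$ with $u_i\in\cO_Y$. The corresponding $u^{I/q}$ lie in $\cE$. Thus $\det\cE-r\frac{q-1}{2q}\hK_Y$ is an effective class, which proves \eqref{det}.

Choose a very ample $H$ on $Y'$ with $\cE(H)$ globally generated. Choose models $Y_l\to Y'$ on which the $B_l$ are defined. The $q$-th power of a section of $\cE(B_l)$ is a section of $qB_l$. By \eqref{crude} and the last inequality of (i),
\begin{equation}\label{A}
h^0(\cE(B_l))\leqslant\frac{(qB_l+MH)^M}{M!}\leqslant
\frac{r\,\bigl(lv-e_l+M\gamma(H)/q\bigr)^M}{M!\,v^{M-1}}.
\end{equation}

\medskip
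{\bf Step 3. A lower bound.} Since $k$ is uncountable, some member of $|H|$ has an integral pull-back to every $Y_l$. Apply \eqref{crude} to the restriction of $B_l$ to that pull-back. This gives
\begin{equation}\label{B}
h^0(B_l-H)\geqslant\dim U_l-(\gamma(H)+o(1))\frac{l^{M-1}}{(M-1)!}.
\end{equation}
Next we show that
\begin{equation}\label{C}
h^0(\cE(B_l))-r\,h^0(B_l-H)\geqslant(\gamma(\det\cE+rH)+o(1))\frac{l^{M-1}}{(M-1)!}.
\end{equation}

For each $j\geqslant l_0$, Fujita's vanishing theorem \cite{Fuj} gives an ample $A_j$ on $Y_j$ such that $\cE(A_j+iB_j)$ and $\cO(A_j+iB_j-H)$ have no higher cohomology for any $i\geqslant0$. For each large $l$ choose $i=l/j+O(1)$ and an effective b-divisor $\Theta_{j,l}\sim B_l-A_j-iB_j$.

Consider the prime divisors of $Y_j$ that occur in $\Theta_{j,l}$, for all $j$ and $l$. There are countably many of them. A very general map $\alpha\colon\cO(-H)^r\to\cE$ is therefore injective, and an isomorphism at all their generic points. Multiplication by the equation of $\Theta_{j,l}$ induces a map
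\[
\frac{H^0(\cE(A_j+iB_j))}{H^0(A_j+iB_j-H)^r}\longrightarrow\frac{H^0(\cE(B_l))}{H^0(B_l-H)^r}.
\]
This map is injective. Indeed, if $s$ maps to zero, the rational section $\alpha^{-1}(s)$ can have poles on $Y_j$ only along components of $\Theta_{j,l}$, and there $\alpha$ is an isomorphism.

By the vanishing, the dimension of the source is the Euler characteristic of the twisted cokernel of $\alpha$. It equals
\[
(\det\cE+rH)\cdot B_j^{M-1}\,\frac{i^{M-1}}{(M-1)!}+O(i^{M-2}).
\]
Letting $l\to\infty$ and then $j\to\infty$ proves \eqref{C}.

\medskip
Combine \eqref{det}--\eqref{C} and divide by $r$. Since $e_l=o(l)$, we get
\[
\beta_l+\frac{q-1}{2q}\gamma(\hK_Y)\leqslant-(1+o(1))\,e_l+\frac{M\gamma(H)}q+o(1).
\]
Here $H$ depends on $q$. However, in \eqref{A} we are free to replace $H$ by the pull-back of a fixed very ample divisor $H_0$ on $Y$, since that bound uses only \eqref{crude}. The error term $M\gamma(H)/q$ then becomes $M\gamma(H_0)/q$. The coefficient of $e_l$ comes from expanding $(lv-e_l)^M$, so it does not depend on $q$. Letting $q\to\infty$ proves (ii). \qed

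\section{Construction of pluricanonical forms}\label{sec:adj}

Here we prove Proposition~\ref{adj}. We produce forms on a cover of the hypersurface $W$, which has large Fano index, and transfer them to $L$. Regularity is tested on valuation rings.

\subsection*{Traces}
Let $F$ be a function field of dimension $m$ over $k$, and let $O\supset k$ be a valuation ring of $F$. Denote by $\omega_O\subset\omega_F$ the $O$-module generated by the forms $du_1\wedge\dots\wedge du_m$ with $u_i\in O$.

For a finite purely inseparable extension $F/F_1$ there is an $F_1$-linear trace $\Tr\colon\omega_F\to\omega_{F_1}$, transitive in towers \cite[\S16]{Kunz}. If $F=F_1(\theta)$ has degree $p$ and $\alpha\in\Omega^{m-1}_{F_1}$, then
\[
\Tr(\theta^{p-1}d\theta\wedge\alpha)=d(\theta^p)\wedge\alpha,\qquad
\Tr(\theta^jd\theta\wedge\alpha)=0\quad(0\leqslant j<p-1).
\]
For $F_1=F^p\cong F$ the trace is the Cartier operator $C$, which satisfies $C(u^p\omega)=uC(\omega)$.

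\begin{lemma}\label{trace}
With $O_1=O\cap F_1$, one has $\Tr(\omega_O)\subset\omega_{O_1}$.
\end{lemma}

\begin{proof}
We may assume that the degree is $p$. By a theorem of Gabber \cite[Appendix~A]{KST}, every finite subset of $O$ lies in a subring $O_1[\theta]$ with $\theta\in O$. Forms of top degree on $F_1$ pull back to zero on $F$. So an element of $\omega_O$ is an $O_1$-combination of forms $\theta^jd\theta\wedge du_2\wedge\dots\wedge du_m$ with $u_i\in O_1$ and $j<p$. Now apply the formulas above.
\end{proof}

Let $L/k(V_0)$ be finite and separable, and let $L_1$ be the separable closure of $k(W)$ in $L$. We pass to cones, setting $\hL=L(x_0)$ and $\hL_1=L_1(x_0)$. Then $\hL=\hL_1(y)$ has degree $p$ over $\hL_1$, and $\hL^p\subset\hL_1$. Elements of $Lx_0^e$ are called homogeneous of degree $e$.

Let $\eta$ be the residue of $dx_0\wedge\dots\wedge dx_n\wedge dy$ along $h=g-y^pf=0$. It has degree $1$. Let $\eta_1$ be the residue of $dx_0\wedge\dots\wedge dx_n$ along $h=0$. If $\eta_1=d(g/f)\wedge\alpha$, then $\eta=\pm f^{-1}dy\wedge\alpha$. Hence
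\begin{equation}\label{tr}
\Tr(fy^{p-1}\eta)=\pm\eta_1.
\end{equation}

An \emph{expansion} of $\xi\in\hL_1$ is an expression $\xi=\sum\psi_J^px^J$ with $\psi_J\in\hL$ and $0\leqslant J_i<p$. Its \emph{length} is the largest $|J|$ that occurs. Put $\xi(T)=\sum\psi_J^pT^J$ in the algebra
\[
\mathcal A=\hL[T_0,\dots,T_n]/(T_i^p-x_i^p).
\]
Let $\Phi\colon\mathcal A\to\hL$ be the coefficient of $(T_0\cdots T_n)^{p-1}$. Fedder's description of the Cartier operator of a complete intersection \cite{Fed} reads
\begin{align}
\bigl(C(\xi y^{p-1}\eta)/\eta\bigr)^p&=\Phi\bigl(\xi(T)\,h(T)^{p-1}(g(T)-y^pf(T))^{p-1}\bigr),\label{fed}\\
\bigl(C(\xi\eta_1)/\eta_1\bigr)^p&=\Phi\bigl(\xi(T)\,h(T)^{p-1}\bigr)\qquad\text{if all }\psi_J\in\hL_1.\label{fed1}
\end{align}

\subsection*{Estimates at a valuation}
Let $O\supset k$ be a valuation ring of $L$. Choose $x_i$ such that all $x_j/x_i$ lie in $O$, and extend $O$ to $\hL=L(x_i)$ by the Gauss rule, with $x_i$ a unit. We denote the extension by $O$ as well, and write its valuation multiplicatively as $|\cdot|$. Its module of top forms is generated by $\omega_{O\cap L}\wedge dx_i/x_i$. Put $O_1=O\cap\hL_1$ and
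\[
\cJ=\{\phi\in\hL:\phi\eta\in\omega_O\},\qquad
\cI=\{\xi\in\hL_1:\xi\eta_1\in\omega_{O_1}\}.
\]
Since $W$ is smooth, $O_1\subset\cI$. The Cartier operator of $\hL$ factors through the trace to $\hL_1$. So Lemma~\ref{trace} and \eqref{tr} show that
\begin{equation}\label{transfer}
\xi\in\cI\quad\Longrightarrow\quad C(\xi fy^{p-1}\eta)\in\omega_O.
\end{equation}
We call $O$ \emph{unramified} if $\cJ=O$.

\begin{lemma}\label{short}
Let $\xi=\sum\psi_J^px^J$ be an expansion.

\emph{(i)} If $\xi\in\cI$ and the length is less than $\delta$, then all $\psi_J$ and $y\psi_J$ lie in $\cJ$. In particular, $1,y\in\cJ$.

\emph{(ii)} If $O$ is unramified, $\xi\in O$ and the length is less than $b$, then all $\psi_J$ lie in $O$.
\end{lemma}

\begin{proof}
Let $\psi$ be a coefficient $\psi_J$ of largest absolute value. Reduce $O[T]/(T_i^p-x_i^p)$ modulo the maximal ideal of $O$, and filter the result by the degree in $T$. The associated graded ring is $\overline S$ over the residue field. The reduction of $\xi(T)/\psi^p$ is non-zero; let $A$ be its top form. Since $p$ divides $n-b$, the reduction of $g(T)$ is $G=\sum\bar x_i^{\,n-b}G_i(T)$, a non-trivial combination of the $G_i$.

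(i) Here $\deg A<\delta$. As $p\delta<b$ and $pb\leqslant a$, three applications of (F1) give $A(fGh)^{p-1}\ne0$.

Suppose that $y\in O$. Then the reduction of
\[
\psi^{-p}\xi(T)f(T)h(T)^{p-1}(g(T)-y^pf(T))^{p-1}
\]
has the non-zero top form $Af(Gh)^{p-1}$. After multiplication by a suitable monomial $T^I$, the image of this element under $\Phi$ is a unit. Apply \eqref{fed} and \eqref{transfer} to $x^I\xi$. We get $\psi\in\cJ$.

Suppose that $y\notin O$. We have
\[
f(T)(g(T)-y^pf(T))^{p-1}=\sum_{j=0}^{p-1}y^{pj}f(T)^{j+1}g(T)^{p-1-j}.
\]
In $\mathcal A$ the last term is the scalar $(g(x)/y)^p\in O$. So the sum, divided by $y^{p(p-2)}$, reduces to $f^{p-1}G$. The same argument now gives $y^{p-2}\psi\in\cJ$.

(ii) By (i), $y\in O$. Lemma~\ref{trace} gives $C(x^I\xi y^{p-1}\eta)\in O\eta$ for all $I$. By (F1), $A(Gh)^{p-1}\ne0$. As above, \eqref{fed} yields $\psi\in O$.
\end{proof}

\begin{lemma}\label{unram}
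If $O$ is unramified, then its centre is a smooth point of $V_0^\circ$ of codimension at most one, and $f\cI\subset O$.
\end{lemma}

\begin{proof}
The centre lies in $V_0^\circ$ because $y\in O$. Suppose that it is a closed point, say with coordinates $x=(1:o_1:\dots:o_n)$. Put $\ell_i=x_i-o_ix_0$, and let $\ell$ have the largest absolute value among $\ell_1,\dots,\ell_p$. The element $\ell_1\cdots\ell_p/\ell^p\in O_1$ has an expansion of length $p$ in which $x_1\cdots x_p$ has coefficient $\ell^{-p}$. Lemma~\ref{short}(i) gives $1/\ell\in\cJ=O$, which is false.

By Lemma~\ref{ufd} the centre is therefore a smooth point. If its codimension is at least two, choose \'etale coordinates $t_1,t_2,\dots$ with $t_1$ and $t_2$ vanishing there and $t_1/t_2\in O$. The form $d(t_1/t_2)\wedge dt_2\wedge\cdots$ shows that $1/t_2\in\cJ$, which is again false.

By smoothness, some $2\times2$ minor $\epsilon$ of the Jacobian matrix of $(h,g-y^pf)$ with respect to the $x_i$ is a unit of $O_1$. We have $\epsilon\eta=\pm dy\wedge dx'$, where $x'$ denotes the remaining $n-1$ coordinates. Then $(y,x')$ is a $p$-basis of $\hL$, and $\hL_1=\hL^p[x']$. For $\xi\in\cI$ write $f\xi/\epsilon=\sum\psi_J^px'^J$. Applying \eqref{transfer} to the products of $\xi$ with monomials in $x'$, we find that all $\psi_J$ lie in $O$. Hence $f\xi\in O$.
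\end{proof}

\begin{lemma}\label{loss}
For any $O$, the ring $O'$ generated by $\cJ$ is an unramified valuation ring, and $\cI\cap O'\subset\cJ^{2p}$.
\end{lemma}

\begin{proof}
The ring $O'$ contains $O$, so it is a localization of $O$. Thus $\omega_{O'}=O'\omega_O=O'\eta$.

Let $\xi\in\cI\cap O'$ with $|\xi|>1$. Then $|\xi|$ is bounded by a power of $|u|$ for some $u\in\cJ$. Choose $i\geqslant0$ with $|u|^{pi}\leqslant|\xi|<|u|^{p(i+1)}$. Then $u^{pi}\in\cI$, so $u^i\in\cJ$ by Lemma~\ref{short}(i). Therefore $\xi\in(u^i\cdot u)^pO\subset\cJ^{2p}$.
\end{proof}

\subsection*{Short expansions}
A homogeneous $\xi\in\hL_1$ has an expansion with homogeneous coefficients in $\hL_1$, because $L_1/k(W)$ is separable. Write
\[
\xi(T)h(T)^{p-1}=\sum_I\phi_I^pT^I,\qquad p\deg\phi_I+|I|=\deg\xi+(p-1)a.
\]
By \eqref{fed1}, the forms $\phi_I\eta_1$ are the images under $C$ of the forms $x^J\xi\eta_1$ with $0\leqslant J_i<p$. Let $\cC(\xi)\subset\hL_1$ be the graded $S$-module generated by the $\phi_I$.

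The pairing $(u,u')\mapsto(C(uu'\eta_1)/\eta_1)^p$ on $\hL_1$ over $\hL_1^p$ is perfect, and it comes by base change from $k(W)(x_0)$. Hence the $\phi_I$ determine $\xi$. If they all lie in $k(W)(x_0)$, then so does $\xi$.

\begin{lemma}\label{expand}
Suppose that $\cC(\xi)$ vanishes in degrees less than $-r$, where $\deg\xi+pr\leqslant2a$. Then $\xi$ has an expansion with homogeneous $\psi_J\in\cC(\xi)$ and $p\deg\psi_J+|J|=\deg\xi$. In particular, its length is at most $\deg\xi+pr$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the $k$-vector space of $p$-th powers of elements of $\cC(\xi)$. Then $\mathcal B=\bigoplus_I\mathcal NT^I$ is a $k[T]$-submodule of $\mathcal A$. For the filtration by the degree in $T$, its associated graded module is $\mathcal N\otimes_k\overline S$.

The element $\xi(T)h(T)^{p-1}\in\mathcal B$ has degree at most $(p+1)a$ in $T$. It is killed by $h(T)$, since $h(T)^p=h(x)^p=0$. By (F2), its top form is a multiple of $h^{p-1}$. Subtract the corresponding multiple of $h(T)^{p-1}$ and repeat. We obtain $\xi(T)h(T)^{p-1}=A(T)h(T)^{p-1}$ with $A\in\mathcal B$, and $A$ may be taken homogeneous. Since the $\phi_I$ determine $\xi$, we have $\xi=A(x)$.
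\end{proof}

\subsection*{The global construction}
In case (i) of Proposition~\ref{adj} put $N=0$. In case (ii), since $R$ is factorial, we may change $N$ by a principal divisor so that its push-forward to $V_0$ is a multiple of $\{x_0=0\}$. For each $O$ let $\pi\in L$ be a local equation of $N$ at $O$. By Lemma~\ref{unram}, in both cases \emph{we can take $\pi\in L_1$ whenever $O$ is unramified.}

It suffices to prove the following claim.
\begin{itemize}
\item[($\star$)] There are $m\geqslant1$ and a homogeneous $\phi\ne0$ of degree at most $-m$ such that $\pi\phi\in\cJ^m$ for every $O$.
\end{itemize}
Indeed, after multiplying by a power of $x_0$ we may assume that $\deg\phi=-m$. Then $\phi\eta^m$ has degree $0$, so it corresponds to a non-zero $\theta\in\omega_L^{\otimes m}$. For each valuation ring $O$ of $L$ we have
\[
\pi\theta=u_0(du_1\wedge\dots\wedge du_M)^m\qquad\text{with }u_i\in O.
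\]
Such an expression remains valid on a neighbourhood of $O$ in the Zariski--Riemann space, which is quasi-compact. So finitely many functions $u_i$ suffice. Take a model $Y$ on which all of them are morphisms to $\PP^1$. Then the class $m\hK_Y+N$ is effective. As $\gamma(N)\geqslant0$, this gives $\kappa\geqslant-\gamma(N)/m\geqslant-\gamma(N)$, as required.

For $i\geqslant1$, let $\cM_i$ be the set of homogeneous $\xi\in\hL_1$ such that $\pi^{p^i}\xi\in\cI$ for every $O$. Let $\cM_i'\subset\cM_i$ consist of those $\xi$ that also satisfy $\pi^{p^i}\xi\in O$ for every unramified $O$. By Lemma~\ref{unram},
\begin{equation}\label{fM}
f\cM_i\subset\cM_i'.
\end{equation}
If $\xi\in\cM_{i+1}$, the homogeneous elements of $\cC(\xi)$ lie in $\cM_i$. This follows from Lemma~\ref{trace}, since $\pi^{p^i}\in L_1$.

\begin{lemma}\label{neg}
The set $\cM_1'$ contains a non-zero element of degree $-1$.
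\end{lemma}

\begin{proof}
Any negative degree will do, as we can multiply by $x_0$.

\emph{Case \emph{(i)}.} Here the sets $\cM=\cM_i$ and $\cM'=\cM_i'$ do not depend on $i$. Suppose that $\cM'$ has no elements of negative degree. By \eqref{fM}, all degrees in $\cM$ are at least $-\delta$. Call an element \emph{new} if it is not in $k(W)(x_0)$. As $L_1\ne k(W)$, there are new homogeneous elements integral over $S/(h)$, and they lie in $\cM$.

Let $\xi\in\cM$ be new and of minimal degree $e$. Some $\phi_I$ is new, so $pe\leqslant e+(p-1)a$, that is, $e\leqslant a$. Lemma~\ref{expand} applies with $r=\delta$, and some $\psi_J$ is new. Hence $pe\leqslant e$, that is, $e\leqslant0$.

Thus $f\xi$ is a new element of $\cM'$ of degree at most $\delta$. Let $\xi'\in\cM'$ be new and of minimal degree. Lemma~\ref{expand} gives it an expansion of length at most $(p+1)\delta<b$. By Lemma~\ref{short}(ii), the coefficients $\psi_J$ lie in $\cM'$. Minimality now forces $\deg\xi'=0$. As no $\psi_J$ has negative degree, $\xi'=\psi_0^p$, and $\psi_0\in\cM'$ is again new of degree $0$. Repeating, we get $\xi'\in\bigcap_iL_1^{p^i}=k$, a contradiction.

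\emph{Case \emph{(ii)}.} As $N$ is big, for large $i$ there is a non-zero $s\in\hL$ of degree $-1$ with $\pi^{p^{i-1}}s\in O$ for all $O$. Then $s^p\in\cM_i'$. Let $i$ be minimal such that $\cM_i'$ has an element $\xi$ of degree $-1$, and suppose that $i\geqslant2$.

By \eqref{fM}, all degrees in $\cM_{i-1}$ are at least $-\delta$. Lemma~\ref{expand} gives an expansion of $\xi$ of length less than $p\delta$, with coefficients in $\cM_{i-1}$ of negative degree. By Lemma~\ref{short}(ii), applied to $\pi^{p^i}\xi$, they lie in $\cM_{i-1}'$. This contradicts the choice of $i$.
\end{proof}

Fix $\xi$ as in Lemma~\ref{neg}.

\begin{lemma}\label{twist}
Let $\phi\in\cC(\xi)$ be homogeneous. Then $\pi f\phi\in O$ for every unramified $O$. If $\pi\phi\in O$ for every unramified $O$, then $\pi\phi\in\cJ^{3p}$ for every $O$.
\end{lemma}

\begin{proof}
If $\pi_1\in\hL_1$ and $|\pi_1|\leqslant|\pi|$, then $\pi_1^p\xi\in\cI$, so $\pi_1\phi\in\cI$ by Lemma~\ref{trace}. For unramified $O$ take $\pi_1=\pi$. Lemma~\ref{unram} then gives the first claim.

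For the second claim we may assume that $O$ is not unramified. Let $O'$ be as in Lemma~\ref{loss}, and let $\pi_0\in L_1$ be a local equation of $N$ at $O'$. Since $\pi/\pi_0$ is a unit of $O'$, there are $u\in\cJ$ and $i\in\mathbb Z$ with
\[
|u|^{pi}\leqslant|\pi/\pi_0|<|u|^{p(i+1)}.
\]
Put $\pi_1=\pi_0u^{pi}$. By hypothesis $\pi\phi\in O'$, so $\pi_1\phi\in\cI\cap O'\subset\cJ^{2p}$. Finally, $\pi/\pi_1\in\cJ^p$.
\end{proof}

We can now prove ($\star$). If $\cC(\xi)$ has a non-zero element $\phi$ of degree at most $-\delta-3p$, then $f\phi$ satisfies ($\star$) with $m=3p$, by Lemma~\ref{twist}.

Otherwise Lemma~\ref{expand} gives an expansion $\xi=\sum\psi_J^px^J$ of length less than $p(\delta+3p)<b$. Its coefficients lie in $\cC(\xi)$ and have negative degrees. By Lemma~\ref{short}(ii), $\pi\psi_J\in O$ for every unramified $O$. So if some non-zero $\psi_J$ has degree at most $-3p$, it satisfies ($\star$) with $m=3p$.

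In the remaining case the length is less than $3p^2\leqslant\delta$. Lemma~\ref{short}(i), applied to $\pi^p\xi$, gives $\pi\psi_J\in\cJ$ for every $O$. Any non-zero $\psi_J$ then satisfies ($\star$) with $m=1$. Proposition~\ref{adj} is proved, and with it Theorem~\ref{main}. \qed

\section{Generalizations}

The proof constrains the monodromy of the cover as well as its degree.

\begin{corollary}
In the situation of Theorem~\ref{main}, let $G\subset S_d$ be the monodromy group of $X\dashrightarrow V$. For every prime $p$ in the stated range, a Sylow $p$-subgroup of $G$ fixes at most one of the $d$ sheets. It fixes none if $X$ is birational to a Mori fibre space over a base of positive dimension.
\end{corollary}

\begin{proof}
Enlarge $K$ so that the Galois closure of $K(X)/K(V)$ has group $G$. The wild inertia group at an extension of $w_0$ is a $p$-subgroup of $G$. The sheets it fixes are those belonging to the separable $w_i$. Steps 1--3 of the proof of Theorem~\ref{main} bound their number.
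\end{proof}

\begin{remark}
The variety $V_0$ enters the proof of Theorem~\ref{main} only through Proposition~\ref{adj}. The congruence modulo $p$ therefore holds for uniruled covers of any variety that has, in some degeneration to characteristic $p$, a component of multiplicity one satisfying that proposition.
\end{remark}

\begin{remark}
Our method gives no information about the inseparable components. A proof of absolute rigidity in the remaining degrees would have to distinguish rationally connected covers from ruled ones, which the arguments above do not do.
\end{remark}

\section{Historical remarks}

Lower bounds for the degree were known for several special kinds of $X$. Koll\'ar \cite[Theorem~4.3]{Kol} introduced reduction modulo $p$ into this subject, and proved divisibility results for covers of very general hypersurfaces by \emph{ruled} varieties. Schreieder \cite{Sch} obtained strong bounds for \emph{rational} $X$ from torsion orders. Chen and Stapleton \cite{CS} proved the congruence $d\equiv0,1\pmod p$, for suitable primes, when \emph{$X=V$}. Theirs is the closest predecessor of Theorem~\ref{main}, and the count of separable components follows their paper and Koll\'ar's.

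Those arguments use that components of a degeneration of $X$ are ruled or separably uniruled, or that $X$ has a decomposition of the diagonal. An arbitrary rationally connected variety has neither property. To our knowledge, rationally connected covers had not previously been excluded in any degree $d\geqslant3$ without a Galois hypothesis or a restriction on $X$. For a related result in degree two on conic bundles, see \cite{DJR}.

The degeneration in Section~\ref{sec:deg} is a variant of Mori's construction \cite{Mori}, as used in \cite{Kol}. The calculus of Jordan blocks in Lemma~\ref{forms} is that of Han and Monsky \cite{HM}. The function $\gamma$ is a positive intersection product in the sense of \cite{BFJ}. The use of the determinant of the Frobenius push-forward to control a second coefficient is modelled on the work of Huneke, McDermott and Monsky on Hilbert--Kunz functions \cite{HMM}. The modules $\cC(\xi)$ are analogues of the Frobenius roots of ideals, whose degrees were bounded in \cite{BMS}.

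\begin{thebibliography}{BCHM}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem[BMS]{BMS} M. Blickle, M. Musta\c t\u a and K. Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. {\bf 57} (2008), 43--61.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. {\bf 18} (2009), 279--308.

\bibitem[CS]{CS} N. Chen and D. Stapleton, \emph{Rational endomorphisms of Fano hypersurfaces}, arXiv:2103.12207.

\bibitem[DJR]{DJR} J. Diller, L. Ji and E. Riedl, \emph{Nonexistence of degree two rational multisections of conic bundles over the plane}, arXiv:2609.00185.

\bibitem[Epp]{Epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. {\bf 19} (1973), 235--249; correction by F.-V. Kuhlmann, Invent. Math. {\bf 153} (2003), 679--681.

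\bibitem[Fed]{Fed} R. Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. {\bf 278} (1983), 461--480.

\bibitem[Fuj]{Fuj} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. {\bf 1016}, Springer, 1983, 519--528.

\bibitem[HM]{HM} C. Han and P. Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. {\bf 214} (1993), 119--135.

\bibitem[HMM]{HMM} C. Huneke, M. McDermott and P. Monsky, \emph{Hilbert--Kunz functions for normal rings}, Math. Res. Lett. {\bf 11} (2004), 539--546.

\bibitem[KST]{KST} M. Kerz, F. Strunk and G. Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. {\bf 157} (2021), 1143--1171.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

\bibitem[Kunz]{Kunz} E. Kunz, \emph{K\"ahler differentials}, Vieweg, 1986.

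\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Mori]{Mori} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. {\bf 15} (1975), 619--646.

\bibitem[P05]{P05} A. V. Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. {\bf 69} (2005), 1225--1255.

\bibitem[P20]{P20} A. V. Pukhlikov, \emph{Rationally connected rational double covers of primitive Fano varieties}, \'Epijournal G\'eom. Alg\'ebrique {\bf 4} (2020), Article 18.

\bibitem[P21]{P21} A. V. Pukhlikov, \emph{Remarks on Galois rational covers}, Math. Notes {\bf 110} (2021), 242--247.

\bibitem[Sch]{Sch} S. Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory {\bf 15} (2021), 241--270.

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

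\end{thebibliography}

\end{document}
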